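\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\pow}{\mathscr P}
\newcommand{\I}{\mathscr I}
\newcommand{\F}{\mathscr F}
\newcommand{\G}{\mathscr G}
\newcommand{\TA}{\mathrm{TA}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sm}{\setminus}
\newcommand{\rs}{{\upharpoonright}}
\newcommand{\too}{\rightsquigarrow}
\newcommand{\norm}[1]{\lVert #1\rVert}
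\newcommand{\ess}[1]{\lVert #1\rVert_{\mathrm e}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sh}{sh}

\title[Isomorphisms of corona algebras]{Isomorphisms of corona algebras under Todor\v cevi\'c's Axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ and $B$ be separable C*-algebras. We prove from Todor\v cevi\'c's Axiom alone that every isomorphism $\M(A)/A\to\M(B)/B$ has a Borel graph, in fact an $F_{\sigma\delta}$ graph. This removes Martin's Axiom from McKenney's theorem on reduced products of UHF algebras and from Vignati's extension of it to all coronas. We show that the conclusion cannot be made algebraic: in $\ZFC$, every reduced product of infinite-dimensional UHF algebras, or of separable unital algebras not of type I, has a Borel automorphism which is lifted by no $*$-homomorphism. Finally, we construct in $\ZFC$ a separable, nonunital C*-algebra whose corona has no automorphism but the identity. This refutes the conjecture of Coskey and Farah on the Continuum Hypothesis.
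\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a separable, nonunital C*-algebra with multiplier algebra $\M(A)$. Its \emph{corona} is $\Q(A)=\M(A)/A$, and we write $\pi$ for the quotient map. Three examples are the Calkin algebra, the algebra $C(X^*)$ where $X^*=\beta X\sm X$ is the remainder of a locally compact Polish space, and the \emph{reduced product} $\prod A_n/\bigoplus A_n$ of a sequence of separable unital algebras. The unit ball $\M(A)_1$ is Polish in the strict topology, so one can ask whether a map between coronas is definable.

\begin{defn}[\cite{CF}]
The \emph{graph} of an isomorphism $\vp:\Q(A)\to\Q(B)$ is
\[
 \Gamma_\vp=\{(a,b)\in\M(A)_1\times\M(B)_1:\vp(\pi(a))=\pi(b)\},
\]
and $\vp$ is \emph{trivial} if $\Gamma_\vp$ is Borel.
\end{defn}

The Continuum Hypothesis ($\CH$) yields nontrivial automorphisms of $C(\NN^*)$ and of the Calkin algebra \cite{Ru,PW}, while forcing axioms exclude them \cite{Ve,F11}. Coskey and Farah \cite{CF} proposed that both phenomena are general.

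\begin{conj}\label{conj.CH}
Under $\CH$, $\Q(A)$ has a nontrivial automorphism whenever $A$ is separable and nonunital.
\end{conj}

\begin{conj}\label{conj.FA}
Under forcing axioms, all automorphisms of $\Q(A)$ are trivial whenever $A$ is separable and nonunital.
\end{conj}

McKenney \cite{McK} showed that isomorphisms between reduced products of UHF algebras are trivial, assuming Todor\v cevi\'c's Axiom ($\TA$, also written $\mathrm{OCA}_{\mathrm T}$) and Martin's Axiom for $\aleph_1$ dense sets ($\MA$). McKenney and Vignati \cite{MV21} extended this to a large class of algebras with the metric approximation property. Vignati \cite[Theorem~B]{V22} then reached all separable algebras, again from $\TA+\MA$. It is known that $\TA$ suffices for the Calkin algebra, by Farah \cite{F11}, and for $C(\NN^*)$, by De Bondt, Farah and Vignati \cite{DFV}. The lifting theorems for reduced products in \cite{DFV,DV} still use a fragment of $\MA$, and the problem of removing it is raised in \cite{DFV}. Our main result is that $\TA$ suffices for every corona.

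\begin{thm}\label{main.borel}
Assume $\TA$, and let $A$ and $B$ be separable, nonunital C*-algebras. Then every isomorphism $\vp:\Q(A)\to\Q(B)$ is trivial. More precisely, $\Gamma_\vp$ is $F_{\sigma\delta}$ and is not $G_{\delta\sigma}$.
\end{thm}

The proof gives a formula for $\Gamma_\vp$ in terms of one function from a countable set into $B$; see \eqref{eq.graph}. It also removes Martin's Axiom from the lifting theorems of \cite{DFV,DV} (Corollary~\ref{metric}). The following consequences were known under $\TA+\MA$ \cite{McK,V22,DV}.

\begin{cor}\label{main.cor}
Assume $\TA$.
\begin{enumerate}
\item Let $A_n,B_n$ be separable, simple and unital, and let $\vp:\prod A_n/\bigoplus A_n\to\prod B_n/\bigoplus B_n$ be an isomorphism. There are a bijection $e$ between cofinite subsets of $\NN$ and maps $h_n:A_{e(n)}\to B_n$ such that $x\mapsto(h_n(x_{e(n)}))_n$ lifts $\vp$. If the algebras are UHF, then $A_{e(n)}\simeq B_n$ for all but finitely many $n$.
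\item Every homeomorphism between remainders of locally compact Polish spaces is induced by a homeomorphism between cocompact subspaces.
\end{enumerate}
\end{cor}

An \emph{algebraic lift} of $\vp$ is a $*$-homomorphism $\alpha:\M(A)\to\M(B)$ with $\pi\alpha=\vp\pi$. It was left open in \cite[\S5]{McK} whether trivial automorphisms of reduced products of UHF algebras have strictly continuous algebraic lifts. Using an example of Johnson \cite{Jo}, Alekseev, Farah and Thom \cite{AFT} found an automorphism which is not algebraically trivial for the reduced power of one nonsimple type I algebra, the unitization of $C([0,1],\mathcal K)$. We settle the UHF case, and with it the case of all simple algebras.

\begin{thm}\label{main.nolift}
Let $A_n$ $(n\in\NN)$ be separable unital C*-algebras, infinitely many of which are not of type I. Then, in $\ZFC$, $\prod A_n/\bigoplus A_n$ has a trivial automorphism with no algebraic lift.
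\end{thm}

\begin{cor}\label{main.dichotomy}
Assume $\TA$, and let $A_n$ be separable, simple and unital. Every automorphism of $\prod A_n/\bigoplus A_n$ has an algebraic lift if and only if all but finitely many $A_n$ are finite-dimensional.
\end{cor}

Some axiom is needed in Theorem~\ref{main.borel}, since Conjecture~\ref{conj.CH} holds for simple algebras and stable algebras \cite{CF}, and for $C_0(X)$ when $X$ is a manifold \cite{V17}. Our last result shows that there is nevertheless an algebra for which no axiom is needed. It refutes Conjecture~\ref{conj.CH} and its commutative version \cite[Conjecture~6.2]{FS}.

\begin{thm}\label{main.rigid}
In $\ZFC$, there is a locally compact, noncompact Polish space $X$ such that the identity is the only homeomorphism of $X^*$ onto itself.
\end{thm}

Section~\ref{sec:prelim} contains background and notation. In Sections~\ref{sec:definable} and~\ref{sec:TA} we lift an isomorphism on many sequences of orthogonal elements. These sections adapt the method of Veli\v ckovi\'c \cite{Ve} and Farah \cite{F00,F11}, which is also that of \cite[\S\S3--4]{McK}. In Section~\ref{sec:coherent} we prove a uniformization theorem which assembles the local lifts without $\MA$, and deduce Theorem~\ref{main.borel} and Corollary~\ref{main.cor}. Theorems~\ref{main.nolift} and~\ref{main.rigid} are proved in Sections~\ref{sec:nolift} and~\ref{sec:rigid}, independently of the rest.

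\section{Preliminaries}\label{sec:prelim}

\subsection{Set theory}

$\TA$ is the following statement.
\begin{quote}
If $X$ is a separable metrizable space and $K_0\subseteq[X]^2$ is open, then either there is an uncountable $H\subseteq X$ with $[H]^2\subseteq K_0$, or $X$ is a countable union of sets $X_n$ with $[X_n]^2\cap K_0=\emptyset$.
\end{quote}
We call such sets $H$ \emph{homogeneous} and such sets $X_n$ \emph{free}. $\TA$ implies $\mathfrak b>\aleph_1$; that is, any $\aleph_1$ members of $\NN^\NN$ are eventually dominated by a single one \cite{To}. We use the Kuratowski--Ulam theorem and the following facts \cite[8.38, 16.1, 18.1, 21.6]{Ke}.

\begin{fact}\label{dst}
Let $X,Y$ be nonempty Polish spaces and let $\Lambda\subseteq X\times Y$ be Borel.
\begin{enumerate}
\item A Baire-measurable map $X\to Y$ is continuous on a dense $G_\delta$.
\item For open $V\subseteq Y$, the set of $x$ whose section $\Lambda_x$ is comeager in $V$ is Borel.
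\item There is a Borel map $F:X\to Y$ such that, for all $x$ outside a meager set, $\Lambda_x\ne\emptyset$ implies $F(x)\in\Lambda_x$. We call $F$ a \emph{selector} for $\Lambda$.
\end{enumerate}
\end{fact}

\subsection{Multipliers and null sequences}

Until the end of Section~\ref{sec:coherent} we fix separable nonunital $A$ and $B$, an isomorphism $\vp:\Q(A)\to\Q(B)$, and an arbitrary map $\Phi:\M(A)_1\to\M(B)_1$ lifting it. Write $\ess b=\norm{\pi(b)}$. On bounded sets with the strict topology, multiplication is continuous, the norm is lower semicontinuous, and $\ess{\cdot}$ is Borel. A bounded strictly Borel map with values in $B$ is norm-Borel, because $B$ is separable and closed balls are strictly closed.

Fix an approximate unit $0=e_0\le e_1\le\cdots$ of $A$ with $e_{n+1}e_n=e_n$. Put $t_n=e_{n+1}-e_n$ and $p_S=\sum_{n\in S}t_n$ for $S\subseteq\NN$. An element $a$ is \emph{supported} on a finite interval $I$ if $t_na=at_n=0$ for $n\notin I$. In that case $p_Sa=ap_S=a$ when $I\subseteq S$, and $p_Sa=ap_S=0$ when $I\cap S=\emptyset$. Elements supported on disjoint intervals are therefore orthogonal. Note that $p_Ixp_I$ is supported on the interval obtained by extending $I$ one step at each end.

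Choose a countable index set $D$, and for $d\in D$ a nonempty finite interval $I_d$ and a contraction $a_d$ supported on $I_d$, so that for each $I$ the set $\{a_d:I_d=I\}$ is dense in the contractions supported on $I$. A set $R\subseteq D$ is \emph{escaping} if $\{d\in R:\min I_d\le m\}$ is finite for every $m$. It is a \emph{block set} if it is infinite and the intervals $I_d$ $(d\in R)$ are pairwise disjoint. Every infinite escaping set contains a block set.

A \emph{null sequence} is a bounded sequence in $A$ (or $B$) which converges strictly to $0$. Any countably infinite set $R$ may serve as the index set. We say that a property holds \emph{for sparse $L\subseteq R$} if every infinite subset of $R$ has an infinite subset all of whose infinite subsets $L$ have the property. This quantifier preserves finite conjunctions.

\begin{lemma}\label{hump}
Let $(x_n)$ be a null sequence of contractions in $A$. There are $d_n\in D$ with $\min I_{d_n}\to\infty$ and $\norm{x_n-a_{d_n}}\to0$. For sparse $L$, the sum $\sum_{n\in L}x_n$ converges strictly, in any order, and $\ess{\sum_{n\in L}x_n}=\limsup_{n\in L}\norm{x_n}$.
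\end{lemma}

\begin{proof}
For fixed $m$ we have $\norm{x_n-(1-e_m)x_n(1-e_m)}\to0$, and $(1-e_m)x_n(1-e_m)$ is the norm limit of $p_{[m,k)}x_np_{[m,k)}$ as $k\to\infty$. This gives the $d_n$. For sparse $L$, the errors $\norm{x_n-a_{d_n}}$ $(n\in L)$ are summable and the intervals $I_{d_n}$ are disjoint, so we may assume $x_n=a_{d_n}$. Orthogonality gives strict convergence and the inequality $\le$. For the reverse inequality, let $a\in A$ and note that $p_{I_{d_n}}(\sum_Lx_k-a)=x_n-p_{I_{d_n}}a$ for $n\in L$, where the last term tends to $0$.
\end{proof}

The second assertion of course applies to all null sequences in $A$ or $B$. For null sequences $x$ in $A$ and $y$ in $B$ with the same index set, define
\[
 x\too y\iff \vp\Big(\pi\Big(\sum_{n\in L}x_n\Big)\Big)=\pi\Big(\sum_{n\in L}y_n\Big)\text{ for sparse }L.
\]
This relation is linear, passes to subsequences, and is unaffected by perturbations tending to $0$ in norm. If $x,y$ are bounded and every subsequence has a further subsequence on which $x\too y$, then $x\too y$.

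\begin{lemma}\label{arrow}
If $x\too y$, then $\norm{x_n}-\norm{y_n}\to0$. If also $\vp(\pi(a))=\pi(b)$, then $(ax_n)\too(by_n)$.
\end{lemma}

\begin{proof}
Along any subsequence on which both norms converge, their limits agree, by Lemma~\ref{hump} and because $\vp$ is isometric. The second assertion follows by multiplying the sums by $a$ and $b$.
\end{proof}

\section{Definable lifts}\label{sec:definable}

This section takes place in $\ZFC$. For subsets $L,S$ of a block set, abbreviate
\[
 \Phi(L)=\Phi\Big(\sum_{d\in L}a_d\Big),\qquad P(S)=\Phi\big(p_{\bigcup_{d\in S}I_d}\big).
\]
Finite changes to $L$ do not affect $\pi(\Phi(L))$, and
\begin{equation}\label{eq.cut}
 \Phi(L)P(S)\equiv P(S)\Phi(L)\equiv\Phi(L\cap S)\pmod B.
\end{equation}
For a block set $R$ and $\e\ge0$, write $R\in\I^\e$ if there is a Borel map $F:\pow(R)\to\M(B)_1$ such that $\ess{F(L)-\Phi(L)}\le\e$ for comeager many $L$. Write $R\in\I^\e_\sigma$ if there are Borel maps $F_k$ $(k\in\NN)$ such that, for comeager many $L$, this inequality holds for some $F_k$.

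Membership of a block set in $\I^\e$ is unaffected by finite changes. It also passes to infinite subsets $R'\subseteq R$: use $L\mapsto F(L\cup M)P(R')$, with $M\subseteq R\sm R'$ given by the Kuratowski--Ulam theorem.

\begin{lemma}\label{stabilizer}
If $R\in\I^\e$ for all $\e>0$, then $(a_d)_{d\in R}\too c$ for some $c:R\to B$ bounded by $2$.
\end{lemma}

\begin{proof}
Let $F_m$ witness $R\in\I^{1/m}$. A selector $F$ for
\[
 \{(L,b):\ess{F_m(L)-b}\le1/m\text{ for all }m\ge1\}
\]
witnesses $R\in\I^0$. Identify $R$ with $\NN$ and put $\delta_n(L)=F(L\cup\{n\})-F(L\sm\{n\})$. By Fact~\ref{dst} there is a dense $G_\delta$ set $G$, invariant under finite changes, on which $F\equiv\Phi\pmod B$, $F$ is strictly continuous, and each $\delta_n$ is a norm-continuous map into $B$. Write $G=\bigcap G_i$ with the $G_i$ open and decreasing.

Choose $0=n_0<n_1<\cdots$ and $z_i\subseteq[n_i,n_{i+1})$ as follows. For every $s\subseteq[0,n_i)$, the cylinder $\{L:L\cap[0,n_{i+1})=s\cup z_i\}$ is to lie in $G_i$, and on its intersection with $G$ each $\delta_n$ with $n<n_i$ is to vary by at most $2^{-i}$. This is arranged by treating the finitely many $s$ in turn, extending $z_i$ each time.

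Let $z=\bigcup_{i\text{ even}}z_i$ and $R'=\bigcup_{i\text{ odd}}[n_i,n_{i+1})$. Then $z\cup L\in G$ for all $L\subseteq R'$. For $n\in R'$ put $c(n)=\delta_n(z)$; this is a null sequence by the continuity of $F$ on $G$. Suppose $L\subseteq R'$ meets each $[n_i,n_{i+1})$ at most once. By telescoping and continuity,
\[
 F(z\cup L)-F(z)=\sum_{n\in L}\delta_n\big(z\cup(L\cap(n,\infty))\big)
\]
strictly. If $n\in L\cap[n_i,n_{i+1})$, the argument of $\delta_n$ agrees with $z$ below $n_{i+2}$, so that term is within $2^{-i-1}$ of $c(n)$. Hence $\sum_Lc(n)\equiv F(z\cup L)-F(z)\equiv\Phi(L)\pmod B$. Define $c$ on the remaining intervals by exchanging the parities.
\end{proof}

The next lemma is a Baire category version of \cite[Proposition~7.7]{F11}.

\begin{lemma}\label{sigma}
If $R\in\I^\e_\sigma$ is partitioned into infinite sets $R_k$ $(k\in\NN)$, then some $R_k$ is in $\I^{2\e}$. Consequently, all but finitely many members of any almost-disjoint family of infinite subsets of $R$ are in $\I^{2\e}$.
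\end{lemma}

\begin{proof}
Let $(F_k)$ witness $R\in\I^\e_\sigma$, and suppose no $R_k$ is in $\I^{2\e}$. Put $T_k=\bigcup_{j\ge k}R_j$. We choose $L_k\subseteq R_k$ recursively and write $L_{<k}=\bigcup_{j<k}L_j$. At stage $k$ we also have a cylinder $N_k\subseteq\pow(T_k)$ and a countable family $\mathscr O_k$ of open subsets of $\pow(R)$ whose sections at $L_{<k}$ are dense in $N_k$. Start with $N_0=\pow(R)$ and with dense open sets such that each $L$ in their intersection has $\ess{F_k(L)-\Phi(L)}\le\e$ for some $k$.

At stage $k$, first shrink $N_k$ so that it lies in the section of one member of $\mathscr O_k$. By bookkeeping, every member of every $\mathscr O_j$ is treated in this way at some stage. Write $N_k=U\times V$ with $U\subseteq\pow(R_k)$ and $V\subseteq\pow(T_{k+1})$. Let $\Lambda$ consist of those $(K,b)\in U\times\M(B)_1$ such that
\[
 \ess{F_k(L_{<k}\cup K\cup M)P(R_k)-b}\le\e\quad\text{for comeager many }M\in V.
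\]
Then $\Lambda$ is Borel, and its sections have $\ess{\cdot}$-diameter at most $2\e$. If $(K,\Phi(K))\in\Lambda$ for comeager many $K\in U$, then a selector for $\Lambda$, extended to $\pow(R_k)$ by finite changes, would witness $R_k\in\I^{2\e}$. So $(K,\Phi(K))\notin\Lambda$ for nonmeager many $K\in U$. By Kuratowski--Ulam we can choose such a $K=L_k$ for which the sections at $L_{<k+1}$ of all members of $\mathscr O_k$ are dense in $V$. The Borel set
\[
 \{M\in V:\ess{F_k(L_{<k+1}\cup M)P(R_k)-\Phi(L_k)}>\e\}
\]
is nonmeager. It therefore contains a countable intersection of open sets which are dense in some cylinder $N_{k+1}\subseteq V$. Add their preimages in $\pow(R)$ to $\mathscr O_k$ to form $\mathscr O_{k+1}$.

Let $L=\bigcup L_k$. Then $L\cap T_k\in N_k$ for every $k$, so $L$ belongs to all members of all $\mathscr O_k$. Thus $\ess{F_k(L)-\Phi(L)}\le\e$ for some $k$, while $\ess{F_k(L)P(R_k)-\Phi(L\cap R_k)}>\e$ for all $k$. This contradicts \eqref{eq.cut}.

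For the last assertion, suppose an infinite sequence of members lies outside $\I^{2\e}$. Make them disjoint by finite changes and add the rest of $R$ to the first one. This partition contradicts what was just proved.
\end{proof}

\section{Local lifts under Todor\v cevi\'c's Axiom}\label{sec:TA}

\begin{lemma}\label{tree}
Assume $\TA$. Let a block set $R$ be partitioned into nonempty finite sets $R_s$ $(s\in2^{<\omega})$, and put $R_x=\bigcup_nR_{x\rs n}$ for $x\in2^\omega$. For each $\e>0$, all but countably many $R_x$ are in $\I^{2\e}_\sigma$.
\end{lemma}

\begin{proof}
Write $P_x=P(R_x)$. Let $X=\{(x,L):L\subseteq R_x\}$, with the separable metrizable topology induced by $(x,L)\mapsto(x,L,\Phi(L),P_x)$. For $\alpha=(x,L)$ and $\beta=(y,M)$ put
\[
 E(\alpha,\beta)=\Phi(L)(P_y-P_x)-P_x(\Phi(M)-\Phi(L)).
\]
Place $\{\alpha,\beta\}$ in $K_0$ if
\[
 x\ne y,\qquad L\cap R_y=M\cap R_x,\qquad \max\{\norm{E(\alpha,\beta)},\norm{E(\beta,\alpha)}\}>\e.
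\]
For $x\neq y$ the set $R_x\cap R_y$ is finite and locally constant in $(x,y)$, so $K_0$ is open.

Suppose $H$ is uncountable and homogeneous, and let $N$ be the union of its second coordinates. For $\alpha=(x,L)\in H$ we have $N\cap R_x=L$. By \eqref{eq.cut}, the elements $u_\alpha=\Phi(L)-P_x\Phi(N)$ and $v_\alpha=\Phi(L)-\Phi(N)P_x$ lie in $B$, and
\[
 E(\alpha,\beta)=u_\alpha(P_y-P_x)-P_x(v_\beta-v_\alpha)\qquad(\alpha,\beta\in H).
\]
By separability there are $\alpha\in H$ and $\beta_j=(y_j,M_j)\in H\sm\{\alpha\}$ with $u_{\beta_j}\to u_\alpha$ and $v_{\beta_j}\to v_\alpha$ in norm and $P_{y_j}\to P_x$ strictly. Then $E(\alpha,\beta_j)$ and $E(\beta_j,\alpha)$ tend to $0$ in norm, a contradiction.

So $X$ is a union of free sets $X_n$. Let $X_n^x=\{L:(x,L)\in X_n\}$. For a finite partial function $\sigma$ from $R_x$ to $2$, let $U^x_\sigma\subseteq\pow(R_x)$ be the corresponding cylinder. Let $Y_{n,\sigma}$ be the set of $x$ such that $\dom\sigma\subseteq R_x$ and $X^x_n$ is dense in $U^x_\sigma$. In the topology induced by $x\mapsto(x,P_x)$, each of the countably many sets $Y_{n,\sigma}$ has countably many isolated points. Fix an $x$ which is not one of these.

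Suppose $x\in Y_{n,\sigma}$, and choose $y_j\in Y_{n,\sigma}\sm\{x\}$ with $P_{y_j}\to P_x$. For $L\in U^x_\sigma$, density provides $M_j(L)\in X_n^{y_j}$ with $M_j(L)\cap R_x=L\cap R_{y_j}$. Choose it to depend only on the finite set $L\cap R_{y_j}$. The set
\[
 \Lambda=\Big\{(L,b)\in U^x_\sigma\times\M(B)_1:\limsup_j\norm{(P_x\Phi(M_j(L))-b)f}\le\e\text{ for all }f\in B_1\Big\}
\]
is Borel, and its sections have norm diameter at most $2\e$. If $L\in X_n^x\cap U^x_\sigma$, then $\norm{E((x,L),(y_j,M_j(L)))}\le\e$ by freeness. Since $(P_{y_j}-P_x)f\to0$ for $f\in B$, we get $(L,P_x\Phi(L))\in\Lambda$. A selector $F_{n,\sigma}$ for $\Lambda$ thus satisfies $\ess{F_{n,\sigma}(L)-\Phi(L)}\le2\e$ for all $L\in X_n^x\cap U^x_\sigma$ outside a meager set.

The sets $X_n^x\cap U^x_\sigma$ with $x\in Y_{n,\sigma}$ cover $\pow(R_x)$ except for the meager set $\bigcup_n(X^x_n\sm\operatorname{int}\overline{X^x_n})$. So the maps $F_{n,\sigma}$ witness $R_x\in\I^{2\e}_\sigma$.
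\end{proof}

\begin{prop}\label{rich}
Assume $\TA$. Let $W_l$ $(l\in\NN)$ be pairwise disjoint subsets of a block set, with $|W_l|=4^l$. There are a block set $R$ meeting every $W_l$ and a map $c:R\to B$, bounded by $2$, with $(a_d)_{d\in R}\too c$.
\end{prop}

\begin{proof}
Enumerate $W_l=\{w(s,t):s,t\in2^l\}$ and put $R_s=\{w(s,t):t\in2^{|s|}\}$. By Lemma~\ref{tree} there is an $x$ with $R_x\in\I^\e_\sigma$ for all $\e>0$. The sets $\{w(x\rs l,y\rs l):l\in\NN\}$, for $y\in2^\omega$, form an uncountable almost-disjoint family in $R_x$. By Lemma~\ref{sigma}, one of them is in $\I^\e$ for all $\e>0$. Apply Lemma~\ref{stabilizer} to it.
\end{proof}

\section{Coherent families}\label{sec:coherent}

In the following definition and theorem, $D$ may be any countable set with a nonempty finite interval $I_d\subseteq\NN$ attached to each element. Escaping sets and block sets are defined as before. Let $(Y,\rho)$ be a nonempty separable metric space. For partial functions $c,c'$ from $D$ to $Y$ put
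\[
 \Delta_\e(c,c')=\{d\in\dom c\cap\dom c':\rho(c(d),c'(d))>\e\}.
\]

\begin{defn}
Let $\F$ be a family of functions from infinite escaping sets into $Y$. It is \emph{coherent} if $\Delta_\e(c,c')$ is finite for all $c,c'\in\F$ and $\e>0$. It is \emph{rich} if, whenever $W_l$ are pairwise disjoint subsets of a block set and $|W_l|=4^l$, the domain of some $c\in\F$ meets every $W_l$.
\end{defn}

\begin{thm}\label{uniform}
Assume $\TA$. If $\F$ is coherent and rich, there is $g:D\to Y$ such that $\Delta_\e(g,c)$ is finite for all $c\in\F$ and $\e>0$.
\end{thm}

Claims~\ref{c.bounded} and~\ref{c.local} below use two ideas from \cite{DFV}. One is the derivation of the principle $\mathrm{OCA}^\#$ from $\TA$, which builds on Moore's work \cite{Mo}. The other is the maximality argument that appears also in \cite{DV,F24}.

\begin{proof}
We may assume that there is an infinite escaping set. Call $\G\subseteq\F$ \emph{large} if, for every sequence $(R_k)$ of infinite escaping sets, there is $c\in\G$ with $\dom c\cap R_k$ infinite for all $k$. Otherwise call $\G$ \emph{small}. A countable union of small families is small. The family $\F$ is large: apply richness to sets $W_l\subseteq R_{k(l)}$, where $k(l)$ takes each value infinitely often.

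Say that $g:D\to Y$ is \emph{$\e$-good on $T$} if $\Delta_\e(g,c)\cap T$ is finite for all $c\in\F$. Write $\G_d=\{c\in\G:d\in\dom c\}$. For large $\G$ we have the following.
\begin{enumerate}
\item[(a)] If $\Delta_\e(g,c)\cap T$ is finite for all $c\in\G$, then $g$ is $2\e$-good on $T$.
\item[(b)] An escaping set contains only finitely many $d$ for which $\G_d$ is small.
\end{enumerate}
For (a), if $\Delta_{2\e}(g,c')\cap T$ were infinite, it would have infinite intersection with $\dom c$ for some $c\in\G$, and then $\Delta_\e(c,c')$ would be infinite. For (b), removing all the small $\G_d$ from $\G$ leaves a large family whose domains avoid all such $d$.

Fix $\e>0$. Suppose first that $T=\bigcup_{n\in\NN} T_n$, where the $T_n$ are finite and nonempty, and $I_d\cap I_{d'}=\emptyset$ whenever $d\in T_n$, $d'\in T_{n'}$ and $n\neq n'$. Such a $T$ is escaping. A \emph{test} is a finite subset of $T$ meeting each $T_n$ at most once. Let $\nu(c,c')$ be the largest size of a test contained in $\Delta_\e(c,c')$.

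\begin{claim}\label{c.bounded}
$\F$ is a countable union of families on each of which $\nu$ is bounded.
\end{claim}

\begin{proof}
Fix an injection $l$ into $\NN$ from the set of finite sequences of pairs $(w,i)$, where $w$ is a test and $i<2$. Let $\mathbb B$ be the Polish space of infinite sequences $\beta=((w_k,i_k))_k$ with $|w_k|=4^{l(\beta\rs k)+1}$ for all $k$. Regard $\F$ as a subspace of $(Y\sqcup\{*\})^D$. On $\mathbb B\times\F$, place $\{(\beta,c),(\beta',c')\}$ in $K_0$ if $\beta\ne\beta'$, their first differing entries have the same test $w$, and $w\subseteq\Delta_\e(c,c')$. This is an open condition.

Suppose $H$ is uncountable and homogeneous. Let $S$ be the set of finite initial segments of first coordinates of members of $H$. By homogeneity, all those first coordinates which extend a given $s\in S$ continue with the same test $w(s)$. By recursion on $l$ choose tests $W_l$ of size $4^l$, no two of which meet the same $T_n$, with $W_{l(s)}\subseteq w(s)$ for $s\in S$. This is possible because fewer than $4^l$ of the $T_n$ are used before stage $l$. Richness gives $c^*\in\F$ whose domain meets every $W_l$.

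Shrink $H$ to an uncountable set on which $\Delta_{\e/2}(c,c^*)$ is a fixed finite set $F$. Only finitely many $W_l$ meet $F$, and members of $H$ split at arbitrarily long nodes. So there are $(\beta,c),(\beta',c')\in H$ whose longest common initial segment $s$ satisfies $W_{l(s)}\cap F=\emptyset$. Take $d\in W_{l(s)}\cap\dom c^*$. Then $d\in\Delta_\e(c,c')$, although $c(d)$ and $c'(d)$ are both within $\e/2$ of $c^*(d)$. This is a contradiction.

Hence $\mathbb B\times\F$ is a union of free sets $X_n$. By the Baire category theorem, for each $c$ there are $n$ and a node $s$ of $\mathbb B$ such that $\{\beta:(\beta,c)\in X_n\}$ is dense among the extensions of $s$. Suppose $c,c'$ share $(n,s)$ and $w\subseteq\Delta_\e(c,c')$ is a test of size $4^{l(s)+1}$. There are $\beta\supseteq s^\frown(w,0)$ and $\beta'\supseteq s^\frown(w,1)$ with $(\beta,c),(\beta',c')\in X_n$, contradicting freeness. Thus $\nu(c,c')<4^{l(s)+1}$.
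\end{proof}

\begin{claim}\label{c.local}
Some function is $4\e$-good on $T$.
\end{claim}

\begin{proof}
Take a large family on which $\nu$ is bounded. Choose a test $w$ of maximal size, possibly empty, for which this family has large subfamilies $\G,\G'$ with $w\subseteq\Delta_\e(c,c')$ for all $c\in\G$ and $c'\in\G'$. Let $T'$ be the set of $d\in T$ such that $\G_d$ is large and $d$ lies in no $T_n$ meeting $w$. By (b), $T\sm T'$ is finite. For $d\in T'$, use separability to choose $g(d)$ such that $\{c\in\G_d:\rho(c(d),g(d))<\e\}$ is large. Then $\{c'\in\G'_d:\rho(c'(d),g(d))>2\e\}$ is small, since otherwise $w\cup\{d\}$ would contradict maximality. Remove these countably many small families from $\G'$, extend $g$ arbitrarily, and apply (a).
\end{proof}

Now let $T$ be any escaping set. Choose $0=m_0<m_1<\cdots$ such that $d\in T$ and $\min I_d<m_{j+1}$ imply $\max I_d<m_{j+2}$. The sets $\{d\in T:\min I_d\in[m_j,m_{j+1})\}$ are finite. Their union over even $j$ is either finite or of the form just treated, and likewise for odd $j$. So on every escaping set there is an $\e$-good function, for every $\e>0$.

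\begin{claim}
For every $\e>0$, some function is $2\e$-good on $D$.
\end{claim}

\begin{proof}
Consider the open set $K_0=\{\{c,c'\}:\Delta_\e(c,c')\ne\emptyset\}$, and suppose $H\subseteq\F$ is homogeneous of size $\aleph_1$. A set is escaping exactly when it meets each countable set $\{d:\min I_d=m\}$ finitely. Since $\mathfrak b>\aleph_1$, one escaping set $T$ almost contains $\dom c$ for every $c\in H$. Let $g$ be $\e/2$-good on $T$. For uncountably many $c\in H$, the set $\Delta_{\e/2}(g,c)$ is the same finite set $F$. By separability two of these, $c\ne c'$, are within $\e$ on $F$. Then $\Delta_\e(c,c')=\emptyset$, a contradiction.

By $\TA$ there is a large free family $\G$. Let $g(d)=c(d)$ for some $c\in\G_d$, whenever there is one. Then $\Delta_\e(g,c)=\emptyset$ for all $c\in\G$, and (a) applies.
\end{proof}

Let $g_k$ be $2^{-k}$-good on $D$. The set $\Delta_{2^{1-k}}(g_k,g_{k+1})$ meets every $\dom c$ finitely, so it contains no infinite escaping set. Hence there is an increasing sequence $(m_k)$ such that $\min I_d<m_k$ on this set. Put $g(d)=g_k(d)$ for the least $k$ with $\min I_d<m_k$. Then $\rho(g(d),g_k(d))\le2^{2-k}$ whenever $\min I_d\ge m_k$. As each $\dom c$ is escaping, $g$ is as required.
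\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.borel}]
Return to the set $D$ of Section~\ref{sec:prelim}, and let $Y$ be the ball of radius $2$ in $B$. Let $\F$ consist of all $c:R\to Y$ such that $R$ is a block set and $(a_d)_{d\in R}\too c$. This family is rich by Proposition~\ref{rich}. It is coherent by Lemma~\ref{arrow}, because $0\too c-c'$ on any infinite common part of the domains. Let $g$ be given by Theorem~\ref{uniform}. Every infinite escaping set has infinite intersection with some $\dom c$, so
\begin{equation}\label{eq.g}
 (a_{d_n})\too(g(d_n))\quad\text{whenever }\min I_{d_n}\to\infty.
\end{equation}
Put $D_m=\{d:\min I_d\ge m\}$. We claim that a pair of contractions $(a,b)$ is in $\Gamma_\vp$ if and only if
\begin{equation}\label{eq.graph}
 \forall k\ge1\ \exists m\ \forall d,d'\in D_m\qquad\norm{b\,g(d)-g(d')}\le\norm{a\,a_d-a_{d'}}+1/k.
\end{equation}
Suppose $(a,b)\in\Gamma_\vp$ and $d_n,d_n'\in D_n$. By \eqref{eq.g} and Lemma~\ref{arrow}, $(aa_{d_n}-a_{d'_n})\too(bg(d_n)-g(d'_n))$, and the norms of these two sequences differ by $o(1)$. This proves \eqref{eq.graph}.

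Conversely, suppose \eqref{eq.graph} holds, and let $b'=\Phi(a)$. Since $\vp$ is onto, there is $z\in\M(A)$ with $\vp(\pi(z))=\pi(b-b')$. Let $\min I_{d_n}\to\infty$. Lemma~\ref{hump} gives $d_n'$ with $\min I_{d'_n}\to\infty$ and $\norm{aa_{d_n}-a_{d'_n}}\to0$. Both $b$ and $b'$ satisfy \eqref{eq.graph}, so $\norm{(b-b')g(d_n)}\to0$. By Lemma~\ref{arrow}, $\norm{za_{d_n}}\to0$. Using Lemma~\ref{hump} again, $\norm{zx_n}\to0$ for every null sequence $(x_n)$. In particular $(ze_n)$ is Cauchy, so $z\in A$. Thus $b-b'\in B$ and $(a,b)\in\Gamma_\vp$.

Each inequality in \eqref{eq.graph} is a strictly closed condition, so $\Gamma_\vp$ is $F_{\sigma\delta}$. Finally, take norm-one elements $x_n\in A$ supported on disjoint intervals. The continuous map $\lambda\mapsto(\sum\lambda_nx_n,0)$ on $[0,1]^\NN$ pulls $\Gamma_\vp$ back to $\{\lambda:\lambda_n\to0\}$. That set is not $G_{\delta\sigma}$ \cite[\S23.A]{Ke}.
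\end{proof}

Let $M_n,N_n$ be separable metric spaces of uniformly bounded diameter. The reduced product $\prod M_n/\mathrm{Fin}$ identifies sequences whose distance tends to $0$. Write $a=_Sb$ if the distance tends to $0$ along $S$. Following \cite{DV}, a map $\psi:\prod M_n/\mathrm{Fin}\to\prod N_n/\mathrm{Fin}$ is \emph{coordinate-respecting} if there is an automorphism $\sigma$ of $\pow(\NN)/\mathrm{Fin}$ such that $a=_Sb$ implies $\psi(a)=_{\sigma(S)}\psi(b)$.

\begin{cor}\label{metric}
Assume $\TA$. Every coordinate-respecting map has a lift $a\mapsto(h_n(a_{e(n)}))_n$, where $e$ is a bijection between cofinite subsets of $\NN$ and $h_n:M_{e(n)}\to N_n$.
\end{cor}

\begin{proof}
By \cite[Theorem~1]{DFV}, $\TA$ implies that $\sigma$ is induced by a bijection between cofinite sets. After reindexing we may assume $\sigma=\mathrm{id}$. Fix a lift $\Psi$ of $\psi$ and countable dense sets $E_n\subseteq M_n$. Let $D=\{(n,x):x\in E_n\}$ and $I_{(n,x)}=\{n\}$, and let $Y$ be the disjoint union of the $N_n$, placed at a large constant distance from one another. For $a\in\prod E_n$ define $c_a(n,a_n)=\Psi(a)_n$. These functions are coherent because $\psi$ respects coordinates. They are rich because each block set lies in some $\dom c_a$.

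Take $g$ from Theorem~\ref{uniform}. For $x\in M_n$ choose $x'\in E_n$ within $2^{-n}$ of $x$, and put $h_n(x)=g(n,x')$ if this is in $N_n$; otherwise define $h_n(x)$ arbitrarily. For any $a$, the sequence $(h_n(a_n))$ is asymptotic to $\Psi(a')$, which represents $\psi([a])$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main.cor}]
(1) In a simple unital C*-algebra, $\sup_{\norm y\le1}\norm{[x,y]}=2\operatorname{dist}(x,\mathbb C1)$ \cite{St}. So both reduced products have center $\ell^\infty/c_0$, and $\vp$ is coordinate-respecting on the unit balls. Take $e$ and $h_n$ from Corollary~\ref{metric}, and redefine $h_n$ off the unit sphere by positive homogeneity. This still lifts $\vp$, because $\vp$ acts on the center by composition with $e$.

The defects of $h_n$ on the unit ball for the $*$-algebra operations tend uniformly to $0$; otherwise a sequence of witnesses would show that $\vp$ is not a $*$-homomorphism. Also $\norm{h_n(1)-1}\to0$. By \cite{MV19}, a map of defect $\e$ from a finite-dimensional C*-algebra to any C*-algebra is within $f(\e)$ of a $*$-homomorphism on the unit ball, where $f$ is universal and $f(\e)\to0$ as $\e\to0$. So for large $n$, every unital matrix subalgebra of $A_{e(n)}$ embeds unitally in $B_n$. The converse follows from $\vp^{-1}$. For UHF algebras this gives $A_{e(n)}\simeq B_n$ by Glimm's classification \cite{G60}.

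(2) The corresponding isomorphism has a Borel graph $\Gamma$, by Theorem~\ref{main.borel}. In codes for $\Gamma$ and the spaces, the assertion that $\Gamma$ is the graph of an isomorphism is $\Pi^1_2$. The assertion that it is induced by a homeomorphism of cocompact subspaces is $\Sigma^1_2$. Pass to a forcing extension satisfying $\TA+\MA$. The first assertion holds there by Shoenfield absoluteness, hence so does the second, by \cite[Theorem~C]{V22}. By absoluteness the second holds in the ground model.
\end{proof}

\section{Automorphisms without algebraic lifts}\label{sec:nolift}

For a finite set $w$ of positive integers, let $q(w)$ count the pairs $i<j$ of consecutive elements of $w$ with $i$ odd and $j$ even. Adding or removing one element changes $q$ by at most $1$, and
\begin{equation}\label{eq.q}
 q(w)-q(w\cap[1,m])-q(w\cap(m,\infty))\in\{0,1\}.
\end{equation}
This is a counting quasimorphism in the style of Brooks \cite{Br}. Exponentials of quasimorphisms are a known obstruction to Ulam stability for groups \cite{BOT}. We shall evaluate $q$ on a central sequence, that is, a bounded sequence which asymptotically commutes with every element.

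\begin{lemma}\label{central}
Let $A$ be separable, unital and not of type I. There are a unital representation of $A$, a unit vector $\Omega$, and central sequences $(p_j)$ of positive contractions and $(s_j)$ of unitaries such that $p_j\Omega\to0$ and $(1-p_j)s_j\Omega\to0$.
\end{lemma}

For a UHF algebra $\bigotimes M_{k_j}$ with $k_j\ge2$ this is immediate. Take the product of the first coordinate states, and in the $j$-th factor let $p_j=e_{22}$ and let $s_j$ exchange the first two basis vectors. The general case follows the argument of \cite[\S3]{KOS}.

\begin{proof}
By \cite{G61}, $A$ has an irreducible representation whose image contains no nonzero compact operator. We suppress it from the notation. Fix a unit vector $\Omega$, a finite $F\subseteq A$ and $\gamma>0$. By \cite[Property~1.3 and \S4]{KOS} there are $x_1,\dots,x_m\in A$ such that $\Psi(b)=\sum x_ibx_i^*$ satisfies
\[
 \Psi(1)\le1,\qquad\Psi(1)\Omega=\Omega,\qquad\norm{[a,\Psi(b)]}\le\gamma\norm b\quad(a\in F,\ b\in A).
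\]
Glimm's lemma gives unit vectors $\eta_n\to0$ weakly with $\langle a\eta_n,\eta_n\rangle\to\langle a\Omega,\Omega\rangle$ for all $a$. Let $V=\operatorname{span}\{x_i^*\Omega\}$. The vectors $x_i^*\eta_n$ are asymptotically orthogonal to $V$, and their Gram matrices converge to that of the $x_i^*\Omega$. So there are isometries $w_n:V\to V^\perp$ with $w_nx_i^*\Omega-x_i^*\eta_n\to0$.

By Kadison transitivity, choose positive contractions $b_n,b_n'\in A$ acting on $V\oplus w_nV$ as the projections onto $w_nV$ and onto $\{v-w_nv:v\in V\}$. Put $p=\Psi(b_n)$ and $k=\Psi(b'_n)$. Since $\Psi(1)\eta_n-\eta_n\to0$, up to errors tending to $0$ we have
\[
 p\Omega=0,\qquad p\eta_n=\eta_n,\qquad k(\Omega+\eta_n)=0,\qquad k(\Omega-\eta_n)=\Omega-\eta_n.
\]
Thus $s=\exp(\pi ik)$ nearly sends $\Omega$ to $\eta_n$, and $(1-p)s\Omega$ is small for large $n$. Both $p$ and $s$ commute with $F$ to within $4\gamma$. Now let $F$ exhaust a dense sequence and let $\gamma\to0$.
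\end{proof}

\begin{prop}\label{approx}
Let $A$ be separable, unital and not of type I, and let $0<\e\le1/20$. There are unitaries $u_n\in A$ with the following properties.
\begin{enumerate}
\item For all $x\in A$, $\limsup_{m,n\to\infty}\norm{\Ad u_n(x)-\Ad u_m(x)}\le6\e\norm x$, and the same holds for $(u_n^*)$.
\item For every $*$-homomorphism $\theta:A\to A$ there is $x\in A_1$ with $\limsup_n\norm{\theta(x)-\Ad u_n(x)}>1/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\Omega$ and $p_j,s_j$ $(j\ge1)$ from Lemma~\ref{central}. For a finite interval $J$ and $f:\pow(J)\to\mathbb R$, put
\[
 f(p)=\sum_{w\subseteq J}f(w)\prod_{j\in J}p_j^w,
\]
where $p_j^w$ is $p_j$ if $j\in w$ and $1-p_j$ otherwise, and the product is taken in increasing order. Let $h_{m,n}$ be the real part of $f(p)$ for $f=q\rs\pow((m,n])$. Put $h_n=h_{0,n}$ and $u_n=\exp(i\e h_n)$.

Fix a dense sequence $(y_j)$ in $A$ and let $\gamma_k=100^{-k}$. Passing recursively to a subsequence before making these definitions, we arrange that $\norm{p_k\Omega},\norm{(1-p_k)s_k\Omega}\le\gamma_k$, and that $p_k$ and $s_k$ commute to within $\gamma_k$ with each of
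\[
 y_j,\quad s_j,\quad p_j,\quad p_j^{1/2},\quad(1-p_j)^{1/2},\quad h_j\qquad(j<k).
\]
Let $\lambda(f)$ be the largest change in $f$ caused by adding or removing one element. We claim that for $x\in A$, $F\subseteq J$ and any vector $\xi$,
\begin{align}
 \norm{f(p)}&\le2\norm f_\infty,\label{eq.1}\\
 \norm{[f(p),x]}&\le\lambda(f)\sum_{k\in J}2^k\norm{[p_k,x]},\label{eq.2}\\
 \norm{(\operatorname{Re}f(p)-f(F))\xi}&\le2\lambda(f)\sum_{k\in J}\norm{(p_k-1_F(k))\xi}.\label{eq.3}
\end{align}
We prove the first two by induction on $|J|$. By the Leibniz rule,
\[
 [f(p),x]=\sum_{k\in J}\ \sum_{v\subseteq J\cap[1,k)}\Big(\prod_{j\in J,\,j<k}p_j^v\Big)[p_k,x]\,f_{k,v}(p),
\]
where $f_{k,v}(w)=f(v\cup\{k\}\cup w)-f(v\cup w)$ for $w\subseteq J\cap(k,\infty)$. So \eqref{eq.2} follows from \eqref{eq.1} for shorter intervals. Next let $j=\min J$ and write $f(p)=p_jf_1(p)+(1-p_j)f_0(p)$. Compare this with
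\[
 p_j^{1/2}f_1(p)p_j^{1/2}+(1-p_j)^{1/2}f_0(p)(1-p_j)^{1/2},
\]
whose norm is at most $\max_i\norm{f_i(p)}$. By \eqref{eq.2} the difference is at most $4\norm f_\infty\sum_{k>j}2^k\gamma_k$. Iterating, $\norm{f(p)}\le(1+4\sum_kk\,50^{-k})\norm f_\infty$, which gives \eqref{eq.1}. For \eqref{eq.3}, treat $f(p)$ and $f(p)^*$ separately. Replace the $p_k$ by the scalars $1_F(k)$ one at a time, starting with the factor next to $\xi$. By \eqref{eq.1}, replacing $p_k$ costs at most $2\lambda(f)\norm{(p_k-1_F(k))\xi}$.

(1) By \eqref{eq.q} and \eqref{eq.1}, $\norm{h_n-h_m-h_{m,n}}\le2$ for $m<n$. By \eqref{eq.2}, $\norm{[h_m,h_{m,n}]}\le1$. For self-adjoint $a,b$ one has $\norm{e^{i(a+b)}-e^{ia}e^{ib}}\le\frac12\norm{[a,b]}$. Hence, with $v_{m,n}=\exp(i\e h_{m,n})$, the unitary $u_n$ is within $3\e$ of both $u_mv_{m,n}$ and $v_{m,n}u_m$. By \eqref{eq.2}, $\sup_{n>m}\norm{[v_{m,n},x]}\to0$ as $m\to\infty$ when $x=y_j$, and so for all $x$. This proves (1).

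(2) Suppose $\limsup_n\norm{\theta(x)-\Ad u_n(x)}\le1/2$ for all $x\in A_1$. Given $y\in A_1$, part (1) shows that $\norm{\theta(u_m^*yu_m)-y}<9/10$ for large $m$. As $\theta$ has closed range, it is onto. So $z_j=s_j^*\theta(s_j)$ is a central sequence.

For $F=\{j_1<\dots<j_r\}$ let $s_F=s_{j_1}\cdots s_{j_r}$, with $s_\emptyset=1$. Moving $p_k$, and $s_k$ if $k\in F$, next to $\Omega$ gives
\[
 \sum_k\norm{(p_k-1_F(k))s_F\Omega}\le\sum_k\Big(\gamma_k+2\sum_{j\ne k}\gamma_{\max(j,k)}\Big)<\tfrac12.
\]
By \eqref{eq.3}, $\norm{(h_n-q(F))s_F\Omega}\le1$ when $F\subseteq[1,n]$. Applying this to $F$ and to $\emptyset$, we get $\norm{u_ns_Fu_n^*\Omega-e^{i\e q(F)}s_F\Omega}\le2\e$. Therefore
\begin{equation}\label{eq.phase}
 |\langle s_F^*\theta(s_F)\Omega,\Omega\rangle-e^{i\e q(F)}|\le\tfrac12+2\e.
\end{equation}
Let $\zeta_0,\zeta_1$ be the weak operator limits of $z_j$ along nonprincipal ultrafilters on the even and the odd numbers. They lie in the center of $A''$, so they commute. For fixed $F$,
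\[
 \norm{s_{F\cup\{j\}}^*\theta(s_{F\cup\{j\}})-s_F^*\theta(s_F)z_j}\to0\qquad(j\to\infty).
\]
Prescribe the parities $i_1,\dots,i_r$ of $j_1,\dots,j_r$, and take ultrafilter limits in $j_r$, then in $j_{r-1}$, and so on. The limit of $s_F^*\theta(s_F)$ is $\zeta_{i_1}\cdots\zeta_{i_r}$. The parity patterns $(10)^t$ and $0^t1^t$ thus have the same limit, while $q$ equals $t$ on the first and $0$ on the second. By \eqref{eq.phase}, $|e^{i\e t}-1|\le1+4\e\le6/5$ for all $t\in\NN$. This fails when $\e t$ is within $\e$ of $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.nolift}]
If $A_n$ is not of type I, take $(u_{n,k})_k$ from Proposition~\ref{approx} with $\e=1/(n+20)$. Otherwise let $u_{n,k}=1$. For $\xi\in\NN^\NN$ put $u_\xi=\pi((u_{n,\xi(n)})_n)$. By part (1), for each $x$ in the reduced product the nets $\Ad u_\xi(x)$ and $\Ad u_\xi^*(x)$ are eventually constant as $\xi$ increases in the pointwise order. Their limits define mutually inverse $*$-homomorphisms. Let $\vp$ be the first. Its graph is Borel, being given by
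\begin{equation}\label{eq.nolift}
 \lim_n\limsup_k\norm{\Ad u_{n,k}(x_n)-y_n}=0.
\end{equation}

Suppose $\alpha$ is an algebraic lift of $\vp$, with coordinates $\alpha_n:\prod_jA_j\to A_n$. We first show that $\alpha_n(1_{\{n\}})=1$ for large $n$. If not, for infinitely many $n$ there is a state $\omega_n$ of $A_n$ vanishing on this projection. Since $\vp$ fixes the center, the bounded finitely additive measures $\mu_n(S)=\omega_n(\alpha_n(1_S))-1_S(n)$ tend to $0$ on every $S\subseteq\NN$. Phillips' lemma then gives $\sum_j|\mu_n(\{j\})|\to0$, whereas $\mu_n(\{n\})=-1$.

So for large $n$ we have $\alpha_n(x)=\theta_n(x_n)$ for a $*$-homomorphism $\theta_n:A_n\to A_n$. For each such $n$ with $A_n$ not of type I, choose $x_n$ for $\theta_n$ by part (2); put $x_n=0$ otherwise. Then $(x,\alpha(x))$ violates \eqref{eq.nolift}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main.dichotomy}]
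An infinite-dimensional simple unital algebra is not of type I, so Theorem~\ref{main.nolift} gives one direction. If almost all $A_n$ are finite-dimensional, then by \cite{MV19} the maps $h_n$ in the proof of Corollary~\ref{main.cor} are within $o(1)$ of $*$-homomorphisms on the unit ball. These form an algebraic lift.
\end{proof}

\section{A rigid corona}\label{sec:rigid}

Rigid compact spaces can be built by attaching distinguishable pieces at a dense set of points \cite{dGW}. We prolong each piece to infinity, so that it can still be recognized in the cohomology of the remainder.

Let $\ell_1,\ell_2,\dots$ be distinct odd primes. Let $Z_k$ be a circle with a disc attached by a map of degree $2\ell_k$, with base point $*$. Thus $\pi_1(Z_k)=\ZZ/2\ell_k$. Give $K=\prod_kZ_k$ a compatible metric. Put $X_0=[0,\infty)\times\{(*,*,\dots)\}$. Given $X_{k-1}$, choose a point $(r_k,x_k)\in X_{k-1}$ and put
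\[
 Z^k=\{z\in K:z(j)=x_k(j)\text{ for }j\ne k\},\qquad X_k=X_{k-1}\cup([r_k,\infty)\times Z^k).
\]
Let $X$ be the closure of $\bigcup X_k$ in $[0,\infty)\times K$. By bookkeeping, arrange that the points $(r_k,x_k)$ are dense in $X$. The space $X$ is locally compact, noncompact and Polish. We call the first coordinate the \emph{height}, and call a set \emph{bounded} if its heights are bounded. For closed $V\subseteq X$, let $V^*=\overline V^{\beta X}\cap X^*$.

Increasing the height keeps a point in $X$, and replacing all coordinates after the $k$-th by $*$ retracts $X$ onto $X_k$. Put $T_k=\{z\in K:z(j)=x_k(j)\text{ for }j<k\}$. The retraction shows that
\begin{equation}\label{eq.support}
 (t,z)\in X\text{ and }z(k)\ne*\quad\Longrightarrow\quad t\ge r_k\text{ and }z\in T_k.
\end{equation}
We have $Z^k\subseteq T_k$ and $\operatorname{diam}T_k\to0$. So each neighborhood in $[0,\infty)\times K$ of a point of $X$ contains $\{r_k\}\times T_k$ for infinitely many $k$. In particular, each ray $L_y=[0,\infty)\times\{y\}$ meets $X$ in a nowhere dense set.

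For a finite cyclic group $G$, we write $H^1(\,\cdot\,;G)$ for \v Cech cohomology, which classifies principal $G$-bundles. On compact Hausdorff spaces it is homotopy invariant and turns inverse limits into direct limits. In particular, a class vanishing on a closed set vanishes on a neighborhood of that set. Likewise, each $c\in H^1(X^*;G)$ extends to $\beta X_{\ge r}$ for some $r$, where $X_{\ge r}$ is the part of $X$ of height at least $r$, and two extensions agree after increasing $r$. Let $c|_k\in H^1(Z_k;G)$ be the restriction of an extension to $\{t\}\times Z^k$, for $t\ge\max(r,r_k)$. It is independent of these choices.

\begin{lemma}\label{detect}
If $c|_k=0$ for all $k$, then $c=0$.
\end{lemma}

\begin{proof}
Represent $c$ by a bundle on $\beta X_{\ge r}$, and let $s\ge r$. The slice of $X$ at height $s$ is the inverse limit of the slices of the $X_k$. Each of those is built from a point by attaching, at single points, the spaces $Z^j$ with $j\le k$ and $r_j\le s$. So the slice of $X$ is connected and the bundle is trivial over it. The same holds for $X\cap([r,s]\times K)$, which deformation retracts onto the slice. The sections over these sets with a prescribed value at one point of height $r$ are unique, so they combine to a section over $X_{\ge r}$. The total space is compact, so this section extends to $\beta X_{\ge r}$.
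\end{proof}

Let $a_k\in H^1(X^*;\ZZ/\ell_k)$ be the pullback of a nonzero class on $Z_k$ under the extension $\beta X\to Z_k$ of the $k$-th coordinate. Then $a_k|_k\ne0$.

Call an infinite set $Y$ of indices \emph{thin} if the sets $T_j$ $(j\in Y)$ are pairwise disjoint, and along $Y$ we have $r_j\to\infty$ and $x_j$ converges in $K$. Fix based maps $f_j:Z_j\to\mathbb RP^2$ which are onto on fundamental groups. For a subset $Y$ of a thin set, define $f_Y:X\to\mathbb RP^2$ by $f_Y(t,z)=f_j(z(j))$ if $j\in Y$ and $z(j)\ne*$, and $f_Y(t,z)=*$ if there is no such $j$. By \eqref{eq.support} this is well defined and continuous. Extend $f_Y$ to $\beta X$, and let $c_Y\in H^1(X^*;\ZZ/2)$ be the pullback of the nonzero class. Then $c_Y|_j\ne0$ exactly when $j\in Y$.

\begin{lemma}\label{invariant}
If $Y$ is thin and $h$ is a homeomorphism of $X^*$, then $h^*c_Y=c_{Y'}$ for some $Y'\subseteq Y$.
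\end{lemma}

\begin{proof}
Put $c=h^*c_Y$. Since $H^1(Z_j;\ZZ/2)=\ZZ/2$, by Lemma~\ref{detect} it suffices to show that $c|_k=0$ for $k\notin Y$. Fix such a $k$ and put $a=h^*a_k$. We have $a\ne0$, and $H^1(Z_j;\ZZ/\ell_k)=0$ for $j\ne k$. So $a|_k\ne0$ by Lemma~\ref{detect}.

The set $E=\{*\}\cup\overline{\{x_j(k):j\in Y\}}\subseteq Z_k$ is compact and countable, and $E'=\{*\}\cup\{f_j(x_k(j)):j<k\}$ is finite. Suppose $(t,z)\in X$ and $z(k)\notin E$. By \eqref{eq.support}, $z(j)=x_k(j)$ for $j<k$, and $z(j)=*$ for $j\in Y$ above $k$. Hence $f_Y(t,z)\in E'$. The closed preimages of $E'$ and $E$ therefore cover $\beta X$. Bundles over countable compact spaces are trivial, so $X^*$ is a union of two closed sets with $c_Y$ vanishing on the first and $a_k$ on the second. The same is then true of $c$ and $a$. Pass to neighborhoods of these two sets in $\beta X$, and restrict to $\{t\}\times Z^k$ for large $t$. We obtain an open cover $Z_k=U_1\cup U_2$ with $c|_k$ trivial on $U_1$ and $a|_k$ trivial on $U_2$.

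Let $\Gamma$ be the free product $\ZZ/2*\ZZ/\ell_k$. Induce a principal $\Gamma$-bundle on $U_1$ from $a|_k$ and one on $U_2$ from $c|_k$, and glue them over $U_1\cap U_2$ by the two trivializations. The projections of $\Gamma$ onto its factors take the resulting bundle to $c|_k$ and $a|_k$. Its monodromy $\ZZ/2\ell_k\to\Gamma$ has finite image, which is thus conjugate into one factor. Since $a|_k\neq0$, that factor is $\ZZ/\ell_k$. Hence $c|_k=0$.
\end{proof}

For $V\subseteq X$, define its \emph{shadow} $\sh(V)$ to be the closure in $[0,\infty)\times K$ of
\[
 \{(t,z):(s,z)\in V\text{ for some }s\ge t\}.
\]
A \emph{box sequence} consists of sets $J_n\times B_n$ whose interiors meet $X$, where the $J_n$ are compact intervals with $\min J_n\to\infty$, and the $B_n$ are pairwise disjoint closed balls converging to a point $y\notin\bigcup B_n$. Every open $O\subseteq[0,\infty)\times K$ with $O\cap X$ unbounded contains a box sequence. Indeed, choose $(t_n,y_n)\in O\cap X$ with $t_n\to\infty$ and $y_n\to y$. Perturb these points off $L_y$, pass to a subsequence with distinct $y_n$, and take small boxes around them.

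\begin{lemma}\label{shadow}
Let $V,W\subseteq X$ be closed. If $h(W^*)\subseteq V^*$ for a homeomorphism $h$ of $X^*$, then $\operatorname{int}_X(W)\sm\sh(V)$ is bounded.
\end{lemma}

\begin{proof}
Otherwise there is a box sequence which misses $\sh(V)$ and whose intersection with $X$ lies in $W$. In each box choose a set $\{r_j\}\times T_j$. The chosen indices form a thin set $Y$. For $j\in Y$ we have $\{r_j\}\times Z^j\subseteq W$, and $[r_j,\infty)\times T_j$ misses $V$. By \eqref{eq.support}, $f_{Y'}$ is constant on $V$ for each $Y'\subseteq Y$, so $c_{Y'}$ vanishes on $V^*$. Lemma~\ref{invariant}, applied to $h^{-1}$, gives $c_Y=h^*c_{Y'}$ for some such $Y'$. So $c_Y$ vanishes on $W^*$. Its defining bundle is then trivial on a neighborhood of $W^*$ in $\beta X$, and hence on $\{r_j\}\times Z^j$ for large $j\in Y$. But there $f_Y=f_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.rigid}]
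We use three consequences of Urysohn's lemma, in which $V,W\subseteq X$ are closed. Every nonempty open subset of $X^*$ contains $(\overline O)^*$ for some unbounded open $O\subseteq X$. If $V$ has unbounded interior, then $V^*$ has nonempty interior. If $W^*\subseteq V^*$, then $W\sm V$ is bounded.

Suppose $h$ is a homeomorphism of $X^*$ other than the identity. It moves some nonempty open set off itself. So there is a box sequence $(J_n\times B_n)$, with $B_n\to y$, such that $V=X\cap\bigcup_n(J_n\times B_n)$ satisfies $h(V^*)\cap V^*=\emptyset$. Note that
\[
 \sh(V)\subseteq L_y\cup\bigcup_n([0,\max J_n]\times B_n).
\]
Choose an unbounded open $O\subseteq X$ with $(\overline O)^*\subseteq h(V^*)$. Then $O\cap V$ is bounded, and so is $O\sm\sh(V)$, by Lemma~\ref{shadow} for $h^{-1}$. Removing $L_y$ and a compact set, we may assume that $O\subseteq\bigcup_n([0,\min J_n)\times B_n)$.

The $B_n$ accumulate only at $y$. So we can choose compact sets $W_m\subseteq O$, with nonempty interiors in $X$ and heights tending to infinity, such that $W_m\subseteq[0,s_m]\times B_{n(m)}$, where the $n(m)$ are distinct and $s_m<\min J_{n(m)}$. Put $W=\bigcup W_m$. Then
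\[
 \sh(W)\subseteq L_y\cup\bigcup_m([0,s_m]\times B_{n(m)}),
\]
so $\sh(W)\cap V=\emptyset$.

Finally, choose an unbounded open $O'\subseteq X$ with $(\overline{O'})^*\subseteq h^{-1}(W^*)\subseteq V^*$. Then $O'\sm V$ is bounded, and $O'\sm\sh(W)$ is bounded by Lemma~\ref{shadow}. These two sets cover $O'$, which is a contradiction.
\end{proof}

\end{document}
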